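# The monodromy generating function of a Fuchsian system to all orders, and its Borel sum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertola, Korotkin and Del Monte computed three terms of the WKB expansion of the generating function of the monodromy symplectomorphism for $2\times2$ Fuchsian systems. We compute the whole expansion, in every rank, with moving poles and varying exponents. It is given by the non-perturbative partition function of topological recursion. In rank two we prove that the expansion is Borel summable and that its sum is the true generating function. As a consequence, the topological recursion free energy of these spectral curves, whose genus is arbitrary, is Borel summable in every saddle-free direction.

## 1. Introduction

The monodromy map of a Fuchsian system $\hbar\Psi'=R(z)\Psi$ is symplectic, so it has a generating function $\mathcal G$. When the poles move, this function determines the isomonodromic tau function together with its dependence on the monodromy [ILP, BK1].

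**Previous results.**

- In [BKD] the coefficients $\mathcal G_{-2},\mathcal G_{-1},\mathcal G_0$ of the formal series $\mathcal G=\sum\hbar^k\mathcal G_k$ are computed in rank two, for fixed poles and exponents. The expansion of the tau function is left open. For scalar second-order equations the first terms are in [BK2, Kl].
- The non-perturbative partition function $Z$ of topological recursion [EM] was conjectured to be a tau function in [BoE]. Its KP integrability is proved in [ABDKS]. Iwaki [Iw] proved that it gives a formal tau function of Painlevé I. Formal Lax systems are constructed from it in [MO, EG] for hyperelliptic curves and in [EGMO] in general. Results in the other direction, from a given system to the recursion [BEM, IMS], use the topological type property, which excludes theta-function terms.
- The free energies grow at most factorially [BEG]. Borel summability is known for certain curves of genus zero: those of hypergeometric type [IK], and those attached to the power-series solutions of the Painlevé equations [P, Cor. 5.5]. In positive genus it is assumed in [Iw, IM, IT]. Coman, Longhi and Teschner [CLT] proposed that the Borel sums are Fourier coefficients of suitably normalized tau functions.

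**New results.** Theorem 1 identifies the generating function with $\log Z$, to all orders, in every rank and in all variables. Corollary 2 gives a closed formula for every $\mathcal G_k$. Theorem 3 proves Borel summability in rank two for $\mathcal G$, for the Painlevé VI and Garnier tau functions with their full set of monodromy parameters, and for the free energy. We make no analytic claim in rank greater than two, and we do not treat irregular poles.

## 2. Setting and statements

### 2.1 Systems and periods

Let $N\ge2$ and $n\ge3$. Let $\mathcal X$ be the manifold of tuples $(z_j,L_j,G_j)_{j=1}^n$, with $z_j\in\mathbb C$ distinct, $L_j$ diagonal and $G_j\in GL_N$, defining systems
$$\hbar\Psi'=R\Psi,\qquad R=\sum_j\frac{R_j}{z-z_j},\qquad R_j=G_jL_jG_j^{-1},\qquad \sum_jR_j=0. \tag{1}$$
We require the discriminant of the polynomial matrix $R\prod_j(z-z_j)$ to have $N(N-1)(n-2)$ distinct roots in $\mathbb C\setminus\{z_j\}$. A Möbius transformation brings the systems of [BKD] to this form.

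All statements are local on $\mathcal X$, and variations of differentials are taken at fixed $z$. Write $\mathbf z=(z_1,\dots,z_n)$ and
$$\theta_{KK}=\hbar^{-1}\sum_j\operatorname{tr}L_jG_j^{-1}dG_j,\qquad H_k=\sum_{j\ne k}\frac{\operatorname{tr}R_jR_k}{z_k-z_j}.$$

The compact spectral curve $\Sigma:\det(y-R)=0$ is smooth, connected and simply ramified over the $z$-sphere. Let $g$ be its genus, $v=y\,dz$, and $\sigma$ the local involution at a ramification point. Let $\mathcal P$ be the set of points over the poles. A point $P\in\mathcal P$ over $z_j$ corresponds to an entry $r_P=\operatorname{res}_Pv$ of $L_j$ and to a column $G_P$ of $G_j$. Note that $\sum r_P=0$.

Fix canonical loops with $a_i\circ b_j=\delta_{ij}$. In the resulting polygon fix disjoint paths from one corner $o$ to the points of $\mathcal P$, and order $\mathcal P$ counterclockwise at $o$. For $\mu\in\{1,\dots,g\}\sqcup\mathcal P$ define $A_\mu,B_\mu$ by
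$$A_i(\eta)=\frac1{2\pi i}\oint_{a_i}\eta,\qquad B_i(\eta)=\oint_{b_i}\eta,\qquad A_P(\eta)=\operatorname{res}_P\eta,$$
$$B_P(\eta)=\lim_{p\to P}\Big(\int_o^p\eta-A_P(\eta)\log(z(p)-z(P))\Big)+\frac{\pi i}2\Big(\sum_{Q<P}-\sum_{Q>P}\Big)A_Q(\eta).$$

Suppose $\eta_1,\eta_2$ have at most simple poles on $\mathcal P$, and otherwise only residue-free poles at the ramification points $b$. Riemann's bilinear relation on the slit polygon reads
$$\sum_\mu\big(A_\mu(\eta_1)B_\mu(\eta_2)-A_\mu(\eta_2)B_\mu(\eta_1)\big)=\sum_b\operatorname{res}_b\Big(\eta_2\int\eta_1\Big). \tag{2}$$
The last term of $B_P$ accounts for the jumps of $\int\eta_1$ across the slits.

Let $u=(u_i)$ be the normalized holomorphic differentials, $\Omega$ the period matrix, $E(p,q)$ the prime form, and $\Theta(w)=\sum_{\nu\in\mathbb Z^g}e^{\pi i\nu\cdot\Omega\nu+2\pi i\nu\cdot w}$. A dot always means a sum over $i=1,\dots,g$ only.

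### 2.2 Voros periods

For $p\in\Sigma$ let $M_0(p)$ be the eigenprojector of $R$ for $y(p)$. By Lemma 4 it extends uniquely to a formal series $M=\sum\hbar^kM_k$ with $M^2=M$ and $\hbar M'=[R,M]$.

Fix a generic covector $\ell$, and let $\chi$ span the image of $M$, with $\ell\chi=1$. Put
$$S=\hbar^{-1}\ell R\chi\,dz=\hbar^{-1}v+S_0+\hbar S_1+\cdots,\qquad \psi=\chi\,e^{\int_oS},\qquad \phi=e^{-\int_oS}\,\ell M.$$
Then $\hbar\psi'=R\psi$, $\hbar\phi'=-\phi R$ and $\psi\phi=M$.

Choose integers $\kappa_i,\kappa_i'$ such that continuation in $p$ along $a_i$ and $b_i$ multiplies $E(p,q)\sqrt{dz(p)dz(q)}$ by $(-1)^{\kappa_i}$ and $(-1)^{\kappa'_i}\exp(-\pi i\Omega_{ii}-2\pi i\int_q^pu_i)$ respectively. The Voros periods are
$$\alpha_i=A_i(S)+\tfrac12\kappa_i,\quad \beta_i=B_i(S)+\pi i\kappa_i',\quad \alpha_P=r_P/\hbar,\quad \beta_P=B_P(S)-\log\ell G_P. \tag{3}$$
Their coefficients of $\hbar^l$, $l\ge-1$, are written $\alpha_\mu^{(l)},\beta_\mu^{(l)}$.

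For traceless $2\times2$ systems the anti-invariant part of $S$ is the WKB differential of [BKD]. So $2\pi i\alpha_i$ and $\beta_i$ are their series $\rho_{a_i},\rho_{b_i}$, which are defined there modulo $\pi i\mathbb Z$.

### 2.3 Topological recursion

Put $t_\mu=A_\mu(v)$ and write $t=(\epsilon,r)$, with $\epsilon_i=t_i$. Then $(\mathbf z,t)$, subject to $\sum r_P=0$, are local coordinates on the space of spectral curves. Indeed the dimensions agree, and a variation fixing them makes $\delta v$ holomorphic with zero $a$-periods.

Let $\omega_{0,1}=v$ and $\omega_{0,2}=d_pd_q\log E$. Define
$$\omega_{h,m+1}(q,I)=\sum_b\operatorname*{res}_{p=b}\frac{\int_{\sigma p}^p\omega_{0,2}(q,\cdot)}{2(v(p)-v(\sigma p))}\Big[\omega_{h-1,m+2}(p,\sigma p,I)+{\sum}'\omega_{h_1}(p,I_1)\,\omega_{h_2}(\sigma p,I_2)\Big].$$
The primed sum is over $h_1+h_2=h$ and $I_1\sqcup I_2=I$, omitting terms that contain $\omega_{0,1}$. The free energies are
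$$F_0=\tfrac12\sum_\mu t_\mu B_\mu(v),\qquad F_1=-\tfrac12\log\tau_B-\tfrac1{24}\sum_b\log\frac{dy}{d\sqrt{z-z(b)}}(b),$$
$$F_h=\frac1{2-2h}\sum_b\operatorname{res}_b\Big(\omega_{h,1}\int v\Big)\qquad(h\ge2).$$
Here $\tau_B$ is the Bergman tau function of the covering: $\partial\log\tau_B/\partial z(b)=\operatorname{res}_b\,\omega_{0,2}(p,\sigma p)/dz$.

Set $F=\sum\hbar^{2h-2}F_h$ and $\omega_m=\sum\hbar^{2h-2+m}\omega_{h,m}$. Let $\hat\omega_m$ be the disconnected version: the sum, over set partitions of the variables, of products of $\omega$'s. We use the following results of [EO, BEO], with signs normalized by $\omega_{0,1}=v$.

**(T1)** For $2h-2+m>0$, $\omega_{h,m}$ is symmetric, has zero $a$-periods, and has only residue-free poles at ramification points.

**(T2)** The linear and quadratic loop equations hold. In disconnected form they say that
$$\frac{\hat\omega_{m+1}(p,I)+\hat\omega_{m+1}(\sigma p,I)}{dz}\quad\text{and}\quad\frac{\hat\omega_{m+2}(p,\sigma p,I)}{dz^2} \tag{4}$$
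are holomorphic in $z$ at each branch point.

**(T3)** With $J_k(\eta)=\sum_{z(P)=z_k}r_P\operatorname{res}_P\frac{\eta}{z-z_k}$,
$$\hbar\,dF=\sum_\mu B_\mu(\omega_1)\,dt_\mu+\sum_kJ_k(\omega_1)\,dz_k. \tag{5}$$
Under $t\mapsto ct$, the function $F_h$ is multiplied by $c^{2-2h}$ if $h\neq1$, and $F_1$ changes by a constant.

In particular $\nabla_\epsilon F_0=(B_i(v))$ and $\nabla_\epsilon^2F_0=2\pi i\Omega$. Define $\Phi(\nu)\in\hbar\,\mathbb C[\nu][[\hbar]]$ by Taylor expansion:
$$F(\epsilon+\hbar\nu)=\hbar^{-2}F_0+\hbar^{-1}\nu\cdot\nabla_\epsilon F_0+F_1+\pi i\,\nu\cdot\Omega\nu+\Phi(\nu). \tag{6}$$
With $D=\frac1{2\pi i}\nabla_w$, put
$$T(\mathbf z,t,w)=e^{\Phi(D)}\Theta(w),\qquad Z=e^{\hbar^{-2}F_0+F_1}\,T.$$
We regard $\log Z$ as a formal series on $\mathcal X$ by substituting
$$t_\mu=\hbar\alpha_\mu,\qquad 2\pi i\,w_i=\hbar^{-1}\partial_{\epsilon_i}F_0(\mathbf z,t)-\beta_i. \tag{7}$$
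Lemma 7 shows that this makes sense. Equivalently, summing order by order,
$$Z=\sum_{\nu\in\mathbb Z^g}e^{-\nu\cdot\beta}\,e^{F(\hbar\alpha+\hbar\nu)}. \tag{8}$$

### 2.4 Results

**Theorem 1.** For every $N$, as formal one-forms on $\mathcal X$,
$$\Xi:=\theta_{KK}-\hbar^{-2}\sum_kH_k\,dz_k+\sum_\mu\alpha_\mu\,d\beta_\mu\;=\;d\log Z. \tag{9}$$
Along the Schlesinger flows, $\alpha_i$ and $\beta_i$ are constant and $d\log Z=\hbar^{-2}\sum H_kdz_k$.

At fixed $\mathbf z$ and $r$ the generating function is defined by
$$d\mathcal G=\tfrac12\sum_i(\rho_{a_i}d\rho_{b_i}-\rho_{b_i}d\rho_{a_i})+2\pi i\,\theta_{KK},\qquad \rho_{a_i}=2\pi i\alpha_i,\quad\rho_{b_i}=\beta_i.$$
In [BKD] the term $\theta_{KK}$ is written with the opposite sign. With $a_i\circ b_j=\delta_{ij}$, ours is the sign that makes the form closed (Proposition 6).

**Corollary 2.** Up to a constant,
$$\mathcal G=2\pi i\Big(\log Z-\tfrac12\alpha\cdot\beta-\sum_P\alpha_P\beta_P\Big). \tag{10}$$
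For every $k\ge-2$ with $k\ne0$,
$$\mathcal G_k=\frac{2\pi i}{k}\Big(\frac12\sum_{l+m=k}(m-l)\,\alpha^{(l)}\!\cdot\beta^{(m)}+\sum_Pr_P\beta_P^{(k+1)}\Big).$$
With $w^0=\Omega\alpha^{(0)}-\beta^{(0)}/2\pi i$,
$$\frac{\mathcal G_0}{2\pi i}=F_1+\log\Theta(w^0)+\pi i\,\alpha^{(0)}\!\cdot w^0+\tfrac12\big(\alpha^{(1)}\!\cdot\beta^{(-1)}-\alpha^{(-1)}\!\cdot\beta^{(1)}\big)-\sum_Pr_P\beta_P^{(1)}.$$

For example, $\mathcal G_{-2}=-\pi i\sum r_PB_P(v)$, which for $N=2$ is [BKD, Thm 3.1].

Call a series $f=\sum\hbar^kf_k(x)$ *summable* near $x_0$ if, for some $c,C>0$, there is a function $\tilde f$, holomorphic for $x$ near $x_0$, $0<|\hbar|<c$ and $|\arg\hbar|<\pi/2+c$, such that
$$\Big|\tilde f-\sum_{k<K}\hbar^kf_k\Big|\le C^{K+1}K!\,|\hbar|^K\qquad(K\ge0).$$
By Watson's theorem $\tilde f$ is unique and is the Borel sum of $f$ along $\mathbb R_+$.

**Theorem 3.** Restrict to $N=2$, $\operatorname{tr}L_j=0$ and $\det G_j=1$. Suppose that $v^2$ is saddle-free: no trajectory along which $v$ is real runs from a zero to a zero.

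(a) The series $\alpha_i,\beta_i,\beta_P-\beta_Q$, $\log Z$ and (10) are summable. The sums of $2\pi i\alpha_i$ and $\beta_i$ are the homological shear coordinates of the monodromy of (1), and (9) holds for the sums. Thus $\tilde{\mathcal G}$ is the true generating function, and the sum of $\log Z$ is the logarithm of the Jimbo–Miwa–Ueno tau function.

(b) The series $T$ is summable near $(\mathbf z,t,w)$ for every $w\in\mathbb C^g$. If $\Theta(w)\ne0$ and $\hbar$ is small, there is a system with poles $\mathbf z$ whose exact coordinates $\tilde\alpha,\tilde\beta$ satisfy (7). Its tau function is $e^{\hbar^{-2}F_0+F_1}\tilde T$.

(c) The free energy $\sum_{h\ge2}\hbar^{2h-2}F_h$ is summable, with sum $\log\int_{[0,1]^g}\tilde T\,dw$.

Part (c) covers every saddle-free quadratic differential on $\mathbb P^1$ with simple zeros and $n\ge 3$ poles, all double. The genus is $n-3$. Replacing $v$ by $e^{-i\vartheta}v$ gives summability in every saddle-free direction $\vartheta$, hence in all but countably many directions.

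## 3. Formal WKB analysis

Put $\nabla X=\hbar X'-[R,X]$. Let $X^{\rm d}=\sum_pM(p)XM(p)$, summed over a fibre, and $X^{\rm o}=X-X^{\rm d}$.

**Lemma 4.**

1. The series $M$ exists and is unique. Its coefficients are meromorphic, with poles only at ramification points. The projectors over one fibre are mutually orthogonal and sum to $1$. Also $M(P)=M_0(P)$ on $\mathcal P$, and $M(p)+M(\sigma p)$ is holomorphic in $z$ at a branch point.
2. Away from branch points, $\nabla$ commutes with $X\mapsto X^{\rm o}$. If $C\,dz$ is holomorphic except for simple poles at the $z_j$, then $\nabla Y=C^{\rm o}$ has a unique solution with $Y=Y^{\rm o}$. It is holomorphic away from branch points, including at $z_j$ and $\infty$.
3. If $\delta R=\hbar U'+[U,R]$ on an open set, then $\delta M=[U,M]$, $\delta\psi=(U+c)\psi$ and $\delta\phi=-\phi(U+c)$ there, with $c$ a locally constant scalar.

*Proof.* Write (1) locally as $\hbar\partial\Psi=A\Psi$ with $A$ holomorphic. Here $\partial=d/d\xi$ at a regular point and $\partial=\xi\,d/d\xi$ at a pole. Group the eigenvalues of $A$ by their values at $\xi=0$.

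A holomorphic gauge transformation makes the system block diagonal modulo $\hbar$. Since $\operatorname{ad}A$ is invertible on off-diagonal blocks, successive transformations $1+\hbar^kY_k$ make it block diagonal to all orders. Each block projector $\Pi$ satisfies
$$[A,\Pi_k]=\partial\Pi_{k-1},\qquad \Pi_k-\Pi_0\Pi_k-\Pi_k\Pi_0=\sum_{0<l<k}\Pi_l\Pi_{k-l}. \tag{11}$$
These equations determine, respectively, the off-diagonal and the diagonal blocks of $\Pi_k$ relative to $\Pi_0$. This gives uniqueness and meromorphy. At a pole they give $\Pi_k(0)=0$ for $k\geq1$. At a branch point, uniqueness shows that the rank two block projector is $M(p)+M(\sigma p)$. This proves 1.

In the diagonal gauge, $\hbar\partial-\operatorname{ad}A$ is invertible on off-diagonal matrices, because it is so modulo $\hbar$. This proves 2.

For 3, the matrix $\Delta=\delta M-[U,M]$ satisfies $\nabla\Delta=0$ and $\Delta=M\Delta+\Delta M$. So $\Delta=\Delta^{\rm o}$, and $\Delta=0$ by 2. Then $\delta\psi-U\psi$ is a solution of (1) in the image of $M$, hence a constant multiple of $\psi$. The formula for $\phi$ follows from $\psi\phi=M$. ∎

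**Lemma 5.** If $C$ is holomorphic near a branch point, then $\nabla X=C$ has a solution $X=\sum_{k\ge-1}\hbar^kX_k$ with holomorphic coefficients there.

*Proof.* We have $M_0=\operatorname{adj}(y-R)/\partial_y\det(y-R)$. Since $\Sigma$ is smooth, $\operatorname{tr}(M_0C)dz$ is holomorphic on the preimage of a small disc. Let $f$ be a primitive. By Weierstrass division, $f$ is a polynomial in $y$ with coefficients holomorphic in $z$.

Put $X_{-1}=f(z,R)$. It commutes with $R$, and $\operatorname{tr}(M_0X_{-1}')=f'$. Hence $C-X_{-1}'$ is trace-orthogonal to all powers of $R$.

Smoothness also gives $\operatorname{adj}(y-R)\ne0$ on $\Sigma$, so $R$ is cyclic. The image of $\operatorname{ad}R$ is therefore a subbundle, equal to the annihilator of the powers of $R$. Thus $C=X_{-1}'-[R,Y]$ with $Y$ holomorphic, and
$$\nabla(\hbar^{-1}X_{-1}+Y)=C+\hbar Y'.$$
Repeat with $-Y'$ in place of $C$, and iterate. ∎

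Let $\mathcal E$ be the Euler field, defined by $\mathcal EL_j=L_j$ and $\mathcal EG_j=\mathcal Ez_j=0$. Since (1) depends only on $R/\hbar$, the field $\mathcal E+\hbar\partial_\hbar$ annihilates $S,\alpha,\beta$ and $\theta_{KK}$. Put $W_1=\hbar^{-1}\operatorname{tr}(RM)\,dz$. By (11), $M_1$ is off-diagonal relative to $M_0$, so $W_1=v/\hbar+O(\hbar)$.

**Proposition 6.** At fixed $\mathbf z$ the form $\Xi$ is closed, and
$$\Xi=\sum_\mu B_\mu(W_1)\,d\alpha_\mu-\sum_i\big(A_i(W_1)-\alpha_i\big)\,d\beta_i. \tag{12}$$

*Proof.* For a variation $\delta$ fixing $\mathbf z$, put $\eta_\delta=\hbar^{-1}\operatorname{tr}(M\delta R)dz$. The equations for $\psi$ and $\phi$ give
$$\eta_\delta=d(\phi\,\delta\psi)=\delta S+d(\ell M\,\delta\chi). \tag{13}$$
Since $\chi(P)=G_P/\ell G_P$, it follows that
$$A_\mu(\eta_\delta)=\delta\alpha_\mu,\qquad B_i(\eta_\delta)=\delta\beta_i,\qquad B_P(\eta_\delta)=\delta\beta_P+(G_j^{-1}\delta G_j)_{PP}+c_\delta. \tag{14}$$
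The term $c_\delta$ comes from $o$ and is independent of $P$. It drops out below because $\sum\alpha_P=0$.

Take two variations $\delta_1,\delta_2$. Let $Y=Y^{\rm o}$ solve $\nabla Y=(\delta_1R)^{\rm o}$. Near a branch point, let $X$ solve $\nabla X=\delta_1R$ as in Lemma 5. Then $X^{\rm o}=Y$ and $\eta_{\delta_1}=d\operatorname{tr}(MX)$. In particular the forms $\eta_\delta$ have no residues at ramification points. Summing over the sheets,
$$\hbar\operatorname{res}_b\Big(\eta_{\delta_2}\!\int\!\eta_{\delta_1}\Big)=\operatorname{res}_{z(b)}\operatorname{tr}(X^{\rm d}\delta_2R)\,dz=-\operatorname{res}_{z(b)}\operatorname{tr}(Y\delta_2R)\,dz.$$
By the residue theorem, the sum over $b$ is $\sum_j\operatorname{tr}(Y(z_j)\delta_2R_j)$.

The residue of the equation for $Y$ at $z_j$ gives $Y(z_j)=(\delta_1G_j\,G_j^{-1})^{\rm o}$. With $\xi_{aj}=G_j^{-1}\delta_aG_j$, the sum is therefore $\sum_j\operatorname{tr}L_j[\xi_{1j},\xi_{2j}]$. Now (2) and (14) give
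$$\sum_\mu(d\alpha_\mu\wedge d\beta_\mu)(\delta_1,\delta_2)=-\hbar^{-1}\sum_j\operatorname{tr}\big(\delta_1L_j\,\xi_{2j}-\delta_2L_j\,\xi_{1j}-L_j[\xi_{1j},\xi_{2j}]\big).$$
The right side is $-d\theta_{KK}(\delta_1,\delta_2)$, so $\Xi$ is closed.

Finally, contract this identity with $\mathcal E$. Using $\iota_{\mathcal E}d\theta_{KK}=\theta_{KK}$, $\eta_{\mathcal E}=W_1$ and (14), we get (12). ∎

**Lemma 7.** The leading terms of (7) are $t^0=(A_\mu(v))$ and $w^0$. They satisfy
$$\Theta(w^0)\ne0,\qquad \alpha_i^{(0)}=-D_i\log\Theta(w^0).$$
The functions $(\mathbf z,t^0,w^0)$ are local coordinates on the space of matrices $R$ modulo conjugation. Every $w^0$ with $\Theta(w^0)\neq0$ occurs, for suitable $\kappa,\kappa'$.

*Proof.* The first claim follows from $\nabla_\epsilon^2F_0=2\pi i\Omega$.

Put $\psi_0=\chi_0e^{\int S_0}$ and define $\phi_0$ by $\psi_0\phi_0=M_0$. The order $\hbar$ term of the equation for $\psi$ gives $\phi_0\,d\psi_0=0$. So locally $\psi_0=e\exp(-\int\check e\,de/\check ee)$, where $e,\check e$ are nonvanishing holomorphic right and left eigenvectors.

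At a ramification point, $\check ee$ has a simple zero and $\check e(p)e(\sigma p)\equiv0$. Hence the integrand has residue $\frac12$. Therefore $\psi_0\sqrt{dz}$ is locally holomorphic and nowhere zero, apart from simple poles over $\infty$. Its multipliers define a line bundle $\mathcal L$ of degree $g-1$, and $\mathcal L\otimes z^*\mathcal O(1)$ is dual to the eigenline bundle.

For generic $q$,
$$k(p)=\frac{\phi_0(q)\psi_0(p)}{z(p)-z(q)}\sqrt{dz(p)dz(q)}$$
is a section of $\mathcal L$ whose only pole is simple and lies at $q$. By the residue theorem, every holomorphic section of $K_\Sigma\otimes\mathcal L^{-1}$ vanishes at $q$, and hence identically. By Riemann–Roch, $H^0(\mathcal L)=0$.

By the choice of $\kappa,\kappa'$, the function $kE$ has the multipliers of $e^{2\pi i\alpha^{(0)}\cdot\int_q^pu}\,\Theta(w^0+\int_q^pu)$. Riemann's vanishing theorem [Fay] gives $\Theta(w^0)\ne0$. Since a section of $\mathcal L$ is determined by its pole,
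$$k(p)E(p,q)=e^{2\pi i\alpha^{(0)}\cdot\int_q^pu}\;\frac{\Theta(w^0+\int_q^pu)}{\Theta(w^0)}.$$
The left side is $1+O((z(p)-z(q))^2)$, because $\phi_0d\psi_0=0$. The vanishing of the linear term for all generic $q$ is the formula for $\alpha^{(0)}$.

By Beauville's theorem [Be, Thm 1.4], $R\mapsto\mathcal L$ identifies the conjugacy classes with spectral curve $\Sigma$ with the line bundles of degree $g-1$ without sections. Even changes of $\kappa,\kappa'$ shift $w^0$ by an arbitrary lattice vector. This proves the last two claims. ∎

We may therefore re-expand any series on this quotient space in the variables $(\mathbf z,t,w)$ of (7).

The form $\Xi$ descends to the quotient. Indeed, conjugation shifts all $\beta_P$ by a common term and preserves $\theta_{KK}$. Rescaling a column $G_P$ changes $\theta_{KK}$ and $\alpha_Pd\beta_P$ by opposite amounts.

At fixed $\mathbf z$ we can thus write $\Xi=d\log\tau(t,w)$. By (12),
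$$D_i\log\tau=A_i(W_1)-\alpha_i=-\alpha_i^{(0)}+O(\hbar). \tag{15}$$

## 4. Correlators

In this section $\mathbf z$ is fixed. We use the determinantal correlators of Bergère and Eynard [BeE]:
$$K(p,q)=\frac{\phi(q)\psi(p)}{z(p)-z(q)},\qquad K(p,p):=\frac{W_1(p)}{dz},\qquad W_m=\det\big(K(p_k,p_l)\big)\prod_{k=1}^m dz(p_k).$$
Set $W_0=1$. Each $W_m$ is symmetric. It depends on $\psi(p_k),\phi(p_k)$ only through $M(p_k)$, and it does so linearly.

Iterated $a$-periods are taken over disjoint copies of the cycles. The choice is irrelevant, since the diagonal poles have no residue (condition (i) below).

**Lemma 8.** $A_{i_1}\cdots A_{i_m}W_m=\tau^{-1}(\alpha_{i_1}+D_{i_1})\cdots(\alpha_{i_m}+D_{i_m})\,\tau$.

*Proof.* Put
$$U(z)=\frac1{2\pi i}\oint_{s\in a_i}\frac{M(s)\,dz(s)}{z(s)-z},$$
and define a formal vector field by $\delta G_j=U(z_j)G_j$, $\delta L_j=0$. Integration by parts gives
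$$\hbar U'+[U,R]=\frac1{2\pi i}\oint\frac{[R(z(s))-R(z),M(s)]}{z(s)-z}\,dz(s)=\sum_j\frac{[U(z_j),R_j]}{z-z_j}=\delta R.$$
The left side is $O(z^{-2})$, so $\delta$ is tangent to $\mathcal X$. By (14),
$$\iota_\delta d\theta_{KK}=-\hbar^{-1}\sum_j\operatorname{tr}\big(U(z_j)dR_j\big)=-d\alpha_i.$$
Proposition 6 then gives $\iota_\delta\sum d\alpha_\mu\wedge d\beta_\mu=d\alpha_i$. Since $(t,w)$ are coordinates, $\delta\alpha=0$ and $\delta\beta_j=-\delta_{ij}$. That is, $\delta=D_i$.

Now apply Lemma 4(3). The scalars $c$ cancel in the determinant. Ignoring them,
$$\delta K(p,q)=\phi(q)\frac{U(z(p))-U(z(q))}{z(p)-z(q)}\psi(p)=-\frac1{2\pi i}\oint_{a_i}K(p,s)K(s,q)\,dz(s).$$
The same formula holds for $p=q$, since $\delta K(p,p)=\operatorname{tr}(U'M)$.

Expanding $W_{m+1}(s,I)$ along the row and column of $s$ yields $A_iW_{m+1}(\cdot,I)=(D_i+A_i(W_1))W_m(I)$. This holds when the points of $I$ do not lie over $z(a_i)$, and extends by continuity. By (15), $D_i+A_i(W_1)=\tau^{-1}(\alpha_i+D_i)\tau$ as operators. Induction on $m$ finishes the proof. ∎

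**Proposition 9.** $W_1=\tau^{-1}\,\omega_1(\epsilon+\hbar D)\,\tau$, where the operator is defined by Taylor expansion in $\epsilon$.

*Proof.* Fix a system, with curve $\Sigma$ and $\epsilon^0=(A_i(v))$. Consider families $(C_m)_{m\ge0}$ of symmetric meromorphic multidifferentials on $\Sigma$ that are power series in $\hbar$. Call such a family *admissible* if the following hold for generic $I$.

(i) As a differential in $p$, $\;C_{m+1}(p,I)-\sum_{q\in I}\omega_{0,2}(p,q)C_{m-1}(I\setminus q)$ has poles only at ramification points.

(ii) At each branch point the following functions are holomorphic:
$$\frac{C_{m+1}(p,I)+C_{m+1}(\sigma p,I)}{dz},\qquad\frac{v(p)C_{m+1}(\sigma p,I)+v(\sigma p)C_{m+1}(p,I)+\hbar\,C_{m+2}(p,\sigma p,I)}{dz^2}.$$

These conditions are linear over $\mathbb C[[\hbar]]$.

*Step 1: an admissible family with $C_0=0$ and zero iterated $a$-periods vanishes.* Suppose not. Divide by the largest possible power of $\hbar$, set $\hbar=0$, and take the least $m$ with $C_{m+1}\ne0$.

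Put $c=C_{m+1}(\cdot,I)/dz$. By (ii), $(y(p)-y(\sigma p))\,c(p)$ is holomorphic. The first factor has a simple zero, so $c\,dz$ is holomorphic at ramification points. By (i) and the minimality of $m$, it is holomorphic everywhere.

By symmetry, $C_{m+1}$ is a combination of products of the $u_i$. Its periods vanish, so it is zero. This is a contradiction.

*Step 2: the system gives an admissible family.* Centre the correlators:
$$C_m(I)=\sum_{I'\subset I}W_{|I'|}(I')\prod_{q\in I\setminus I'}\big(-v(q)/\hbar\big). \tag{16}$$
This is the determinant whose diagonal entries are $(W_1-v/\hbar)/dz$. It is a power series in $\hbar$, and it is regular on $\mathcal P$ and over $\infty$.

If $p\ne q$ lie in one fibre, then $\phi(q)\psi(p)=0$. So $K(p,q)$ is regular there, with value $\hbar^{-1}\phi(q)R\psi(p)$.

At $p=q\in I$, only permutations containing the transposition $(p\,q)$ give a double pole. Its coefficient is $C_{m-1}(I\setminus q)$. After subtracting $\omega_{0,2}(p,q)C_{m-1}(I\setminus q)$, the remainder is symmetric in $p,q$ and has at most a simple pole. It is therefore regular. This proves (i).

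Next we check (4) for $W$. Let $\Pi=M(p)+M(\sigma p)$, which is holomorphic by Lemma 4. The first expression in (4) is linear in $\Pi$, so it is holomorphic.

For the second, let $\boldsymbol\psi$ have columns $\psi(p),\psi(\sigma p)$, and let $\boldsymbol\phi$ have the corresponding rows. Then $\boldsymbol\psi\boldsymbol\phi=\Pi$. The block of the determinant indexed by $p,\sigma p$ is the transpose of $\hbar^{-1}\boldsymbol\phi R\boldsymbol\psi$. The determinant is unchanged under $(\boldsymbol\psi,\boldsymbol\phi)\mapsto(\boldsymbol\psi\gamma,\gamma^{-1}\boldsymbol\phi)$ for $\gamma\in GL_2$. We may thus compute it from a holomorphic factorization of $\Pi$, so it is holomorphic.

Finally, (4) implies (ii), because $y(p)+y(\sigma p)$ and $y(p)y(\sigma p)$ are holomorphic.

*Step 3: the recursion gives admissible families.* Define $C_m^{\rm TR}(\nu)$ by (16), with $W$ replaced by the Taylor expansion of $\hat\omega(\epsilon^0+\hbar\nu)$. It is a power series in $\hbar$ with coefficients polynomial in $\nu$.

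Condition (i) follows from (T1), since the singular parts of $v$ and $\omega_{0,2}$ do not depend on $\epsilon$. The functions (4) are holomorphic on a fixed disc for all nearby $\epsilon$. By Cauchy's formula, so are their $\epsilon$-derivatives. This gives (ii). By (T1),
$$A_{i_1}\cdots A_{i_m}C_m^{\rm TR}(\nu)=\nu_{i_1}\cdots\nu_{i_m}.$$

*Step 4: comparison.* Define a linear map $\mathbb E:\mathbb C[\nu][[\hbar]]\to\mathbb C[[\hbar]]$ by
$$\mathbb E f=\tau^{-1}f(\alpha+D-\epsilon^0/\hbar)\,\tau,$$
evaluated at our system, with $\epsilon^0$ treated as a constant. It is well defined by (15).

The family $\mathbb E\,C_m^{\rm TR}$ is admissible. By Lemma 8 it has the same iterated periods as $C_m$. Step 1 gives $C_m=\mathbb E\,C_m^{\rm TR}$, and the case $m=1$ is the proposition. ∎

## 5. Proofs of Theorem 1 and Corollary 2

**Fixed poles.** Let $\partial$ be a constant vector field in $t$, taken at fixed $w$. By (7), (12) and (15),
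$$\hbar\,\partial\log\tau=\sum_\mu B_\mu(W_1)\,\partial t_\mu-(\partial\nabla_\epsilon F_0)\cdot D\log\tau.$$
Insert Proposition 9, then use (5) and (6):
$$\partial\tau=\big[\hbar^{-2}\partial F_0+\partial F_1+\pi i\,D\cdot(\partial\Omega)D+(\partial\Phi)(D)\big]\tau.$$
Together with (15), this shows that $\log\tau-\hbar^{-2}F_0$ is a power series in $\hbar$, after subtracting a constant. Put
$$f=e^{-\Phi(D)}\big(e^{-\hbar^{-2}F_0-F_1}\tau\big)=f_0+\hbar f_1+\cdots,\qquad f_0\neq0.$$
All operators in the bracket commute with $\Phi(D)$. Hence $f$ satisfies the heat equation
$$\partial f=\pi i\,D\cdot(\partial\Omega)D\,f. \tag{17}$$
The period matrix is invariant under $t\mapsto ct$, so (17) gives $\sum t_\mu\partial_{t_\mu}f=0$.

On the other hand, $\mathcal E+\hbar\partial_\hbar$ preserves $\Xi$, so it sends $\log\tau$ to a series with constant coefficients. In the variables $(t,w,\hbar)$ this field is $\sum t_\mu\partial_{t_\mu}+\hbar\partial_\hbar$. By (T3) it annihilates $\hbar^{-2}F_0$ and $\Phi$, and it sends $F_1$ to a constant.

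It follows that $\hbar\partial_\hbar\log f$ has constant coefficients. Thus $f=c(\hbar)f_0$.

By (15) and Lemma 7, $D\log f_0=D\log\Theta$. So $f_0/\Theta$ depends only on $t$. Both $f_0$ and $\Theta$ solve (17), so the ratio is constant. Therefore $\tau$ is a constant multiple of $Z$, which proves (9) at fixed $\mathbf z$.

**Moving poles.** It remains to evaluate (9) on the Schlesinger fields $\mathcal S_k$. Put $U_k=-\hbar^{-1}R_k/(z-z_k)$. The fields are defined by
$$\mathcal S_kz_j=\delta_{jk},\qquad\mathcal S_kL_j=0,\qquad \mathcal S_kG_j=U_k(z_j)G_j\quad(j\ne k),\qquad\sum_k\mathcal S_kG_j=0.$$
They satisfy $\mathcal S_kR=\hbar U_k'+[U_k,R]$. By Lemma 4(3), $\mathcal S_k\psi=(U_k+c_k)\psi$. Continuing this identity around cycles gives $\mathcal S_k\alpha_i=\mathcal S_k\beta_i=0$.

Its leading term at $P$ gives $\mathcal S_k\beta_P=c_k$ when $z(P)\ne z_k$. Moreover $(\partial_z+\sum_k\mathcal S_k)\psi=(\sum_kc_k)\psi$, so $\sum_k\mathcal S_k\beta_P=\sum_kc_k$. Hence $\mathcal S_k\beta_P=c_k$ for all $P$.

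Direct substitution gives $\theta_{KK}(\mathcal S_k)=2\hbar^{-2}H_k$. Since $\sum\alpha_P=0$, we obtain $\Xi(\mathcal S_k)=\hbar^{-2}H_k$.

For the right side of (9), differentiate (8) at fixed $\alpha_\mu,\beta_i$. By (5) and Proposition 9,
$$\mathcal S_k\log Z=Z^{-1}(\partial_{z_k}F)(\epsilon+\hbar D)Z=\hbar^{-1}J_k(W_1).$$
Over $z_k$ we have $\sum r_PM(P)=R_k$. Also $\operatorname{tr}(R_kM'(P))=0$, because $M'(P)$ is off-diagonal relative to $M(P)$, which commutes with $R_k$. Thus $J_k(W_1)=\hbar^{-1}H_k$. This proves Theorem 1. ∎

**Proof of Corollary 2.** Formula (10) is (9) at fixed $\mathbf z$ and $r$.

Write $\log Z=\sum\hbar^kZ_k$ on $\mathcal X$. By (T3), $\mathcal EZ_k=-kZ_k$ for $k\ne0$. Also $\mathcal E\beta^{(m)}=-m\beta^{(m)}$. Contracting (9) with $\mathcal E$ gives
$$kZ_k=\sum_{l+m=k}m\sum_\mu\alpha_\mu^{(l)}\beta_\mu^{(m)}\qquad(k\neq0). \tag{18}$$
Expanding (7) directly gives
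$$Z_0=F_1+\log\Theta(w^0)+\alpha^{(1)}\!\cdot\beta^{(-1)}+\pi i\,\alpha^{(0)}\!\cdot\Omega\alpha^{(0)}.$$
Substitute both into (10). ∎

## 6. Proof of Theorem 3

We use the standard closure properties of summable series [Ba, CRSS]. Summability is preserved by products, substitution into holomorphic functions, differentiation and integration. It is also preserved by composition and inversion of maps $x\mapsto x+O(\hbar)$. Summation commutes with all these operations.

For composition and inversion this follows from the Ramis–Sibuya theorem. That theorem says that a bounded function has a Gevrey-1 expansion exactly when it belongs to a family of bounded holomorphic functions, on sectors covering a punctured disc, whose differences are exponentially small. Composition and inversion preserve this condition.

### 6.1 Periods along trajectories

Since $v^2$ is saddle-free, its separating trajectories cut the sphere into horizontal strips. One trajectory from each strip gives an ideal triangulation with one zero in each triangle, and no $r_P$ is imaginary [GMN, BS].

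Label the eigenvalues so that $L_j=\operatorname{diag}(r_j,-r_j)$ with $\operatorname{Re}r_j>0$. Let $P_j^\pm$ be the corresponding points of $\mathcal P$. Choose the edges so that their lifts avoid the poles of $\chi_0$.

An oriented edge $e$ from $z_j$ to $z_k$ has a unique lift on which $v>0$. This lift runs from $P_j^+$ to $P_k^-$. Put
$$V_e=\operatorname{reg}\!\int_eS+\log\ell G_{P_j^+}-\log\ell G_{P_k^-},$$
where reg removes the logarithmic terms at both ends. Let
$$\Psi_j=\big(G_{P_j^+}+O(z-z_j)\big)(z-z_j)^{r_j/\hbar}$$
be the Frobenius solution of (1). It exists whenever $2r_j/\hbar$ is not a negative integer.

The next lemma is the analogue for systems of known results on Voros symbols [GMN, Al]. We prove it because we need uniformity up to the poles.

**Lemma 10.** The series $V_e$ is summable, and $\tilde V_e=\log\det(\Psi_k,\Psi_j)$, with both solutions continued along $e$.

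*Proof.* We first bound the coefficients of $M$. On a coordinate disc $|\xi|<1$ away from the branch points, use the Nagumo norms $\|f\|_k=\sup(1-|\xi|)^k|f|$. The disc may be centred at a pole. These norms satisfy
$$\|\partial f\|_{k+1}\le3(k+1)\|f\|_k,\qquad \|f_1f_2\|_{k+l}\le\|f_1\|_k\|f_2\|_l.$$
By (11), the numbers $m_k=\|M_k\|_k/k!$ obey $m_k\le C(m_{k-1}+\sum_{0<l<k}m_lm_{k-l})$. They therefore grow at most geometrically. So $M$, and with it $\chi$, is Gevrey-1 near the closures of both lifts of $e$, uniformly in the parameters.

Let $|\vartheta|$ be small. The poles are sources or sinks of the trajectory flow. Hence for all nearby parameters $e$ deforms to a path with $v=e^{i\vartheta}ds$, $s\in\mathbb R$, which approaches its ends exponentially fast.

It suffices to prove the Gevrey estimate on the sectors $|\arg\hbar-\vartheta|\le\pi/2-c$, with $c>0$ small. The choices $\vartheta=\pm2c$ then cover a sector of opening greater than $\pi$. On these sectors $r_j/\hbar$ is never negative.

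Let $\chi^*$ be the truncated Laplace transform, in direction $\vartheta$, of the Borel transform of $\chi$. It has Gevrey expansion $\chi$, satisfies $\ell\chi^*=1$, and equals $\chi_0$ on $\mathcal P$. Put $S^*=\hbar^{-1}\ell R\chi^*dz$ and define $V_e^*$ from $S^*$. Then $V_e^*$ has Gevrey expansion $V_e$.

The error $d\chi^*+S^*\chi^*-\hbar^{-1}R\chi^*dz$ is holomorphic also on $\mathcal P$. Its Gevrey expansion is zero, so it is $O(e^{-c'/|\hbar|})$ for some $c'>0$.

Write a solution of (1) as $e^{\int S^*}\big(\chi^*(p),\chi^*(\sigma p)\big)h(s)$. The frame is uniformly invertible, and
$$\dot h=\operatorname{diag}(0,-\Lambda)h+\mathcal Rh,\qquad \Lambda=2e^{i\vartheta}/\hbar+O(1),\qquad\int_{\mathbb R}|\mathcal R|\,ds=O(e^{-c'/|\hbar|}).$$
Since $\operatorname{Re}\Lambda>0$ for small $\hbar$, the Volterra equation
$$h(s)=\binom10+\int_{-\infty}^s\operatorname{diag}\Big(1,e^{-\int_{s'}^s\Lambda}\Big)\,\mathcal R(s')h(s')\,ds'$$
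has a solution $h=\binom10+O(e^{-c'/|\hbar|})$, uniformly on $\mathbb R$.

After normalization, the resulting solution of (1) has the same leading term as $\Psi_j$ when $s\to-\infty$. Both tend to zero there, so their constant Wronskian vanishes, and they are equal. Letting $s\to+\infty$ and using $\det G_k=1$,
$$\det(\Psi_k,\Psi_j)=e^{V_e^*}h_1(+\infty)=e^{V_e^*}\big(1+O(e^{-c'/|\hbar|})\big).$$
An exponentially small error does not change a Gevrey-1 expansion. ∎

### 6.2 Conclusion

**(a)** Apply (13) with $\delta=\mathcal E$. It shows that $S_k$ has no residues outside $\mathcal P$ for $k\ne0$. The residues of $S_0$ lie in $\frac12\mathbb Z$, by the proof of Lemma 7.

The lifted edges form the 1-skeleton of a cell decomposition of $\Sigma$ with vertex set $\mathcal P$. Hence each of $2\pi i\alpha_i$, $\beta_i$ and $\beta_P-\beta_Q$ is an integer combination of the $V_e$, plus an affine function of $r/\hbar$. By Lemma 10 all these series are summable.

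Consider the cycle surrounding the zeros on the two sides of an edge. Its combination is the alternating sum over the sides of the adjacent quadrilateral. Its Borel sum is therefore the logarithm of the cross-ratio of four Frobenius solutions, modulo $\pi i\mathbb Z$. This is the shear coordinate of the edge. The homological shear coordinates are the linear extension of these, so they are the sums of the closed periods.

The series $\sum_\mu\alpha_\mu\,\hbar\partial_\hbar\beta_\mu$ involves only differences of the $\beta_P$, so it is summable. By (18) it differs from $\hbar\partial_\hbar\log Z$ only in its $\hbar^0$ term. Integrating in $\hbar$ shows that $\log Z$ is summable. Theorem 1 and (10) now pass to the sums.

**(b)** Suppose first that $\Theta(w)\ne0$. By Lemma 7, $(\mathbf z,t,w)$ is the value of $(\mathbf z,t^0,w^0)$ at some system.

By (a), the near-identity map $(\mathbf z,t^0,w^0)\mapsto(\mathbf z,t,w)$ given by (7) is summable. So is its inverse, and the sum of the inverse provides the required system. Composing with the inverse shows that $\log T=\log Z-\hbar^{-2}F_0-F_1$ is summable in the variables $(\mathbf z,t,w)$. The formula for the tau function follows from (a).

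Now suppose that $\Theta(w)=0$. Choose $a\in\mathbb C^g$ with $\Theta(w+\zeta a)\ne0$ for $|\zeta|=1$. The coefficients of $T$ are entire in $w$, so for $w'$ near $w$,
$$T(w')=\frac1{2\pi i}\oint_{|\zeta|=1}T(w'+\zeta a)\,\frac{d\zeta}\zeta .$$
The circle is compact and Borel sums are unique, so the integrand is uniformly summable. Hence $T$ is summable near $w$.

**(c)** By (b) and compactness, $T$ is summable uniformly for $w\in[0,1]^g$. Coefficientwise integration selects the zero Fourier mode:
$$\int_{[0,1]^g}T\,dw=e^{\Phi(0)}=\exp\sum_{h\ge2}\hbar^{2h-2}F_h.$$
This series is summable and has constant term $1$. Its logarithm is therefore summable, with the stated sum. ∎

## References

[ABDKS] A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, *KP integrability of non-perturbative differentials*, arXiv:2412.18592.

[Al] D. Allegretti, *Voros symbols as cluster coordinates*, J. Topol. 12 (2019).

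[Ba] W. Balser, *Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations*, Springer, 2000.

[Be] A. Beauville, *Jacobiennes des courbes spectrales et systèmes hamiltoniens complètement intégrables*, Acta Math. 164 (1990).

[BeE] M. Bergère, B. Eynard, *Determinantal formulae and loop equations*, arXiv:0901.3273.

[BEG] G. Borot, B. Eynard, A. Giacchetto, *The factorial growth of topological recursion*, arXiv:2409.17838.

[BEM] R. Belliard, B. Eynard, O. Marchal, *Integrable differential systems of topological type and reconstruction by the topological recursion*, arXiv:1610.00496.

[BEO] G. Borot, B. Eynard, N. Orantin, *Abstract loop equations, topological recursion and new applications*, Commun. Number Theory Phys. 9 (2015).

[BK1] M. Bertola, D. Korotkin, *Tau-functions and monodromy symplectomorphisms*, Commun. Math. Phys. 388 (2021).

[BK2] M. Bertola, D. Korotkin, *WKB expansion of Yang–Yang generating function and Bergman tau-function*, arXiv:1910.07140.

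[BKD] M. Bertola, D. Korotkin, F. Del Monte, *Generating function of monodromy symplectomorphism for 2×2 Fuchsian systems and its WKB expansion*, arXiv:2211.16615.

[BoE] G. Borot, B. Eynard, *Geometry of spectral curves and all order dispersive integrable system*, SIGMA 8 (2012).

[BS] T. Bridgeland, I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).

[CLT] I. Coman, P. Longhi, J. Teschner, *From quantum curves to topological string partition functions II*, arXiv:2004.04585.

[CRSS] M. Canalis-Durand, J.-P. Ramis, R. Schäfke, Y. Sibuya, *Gevrey solutions of singularly perturbed differential equations*, J. reine angew. Math. 518 (2000).

[EG] B. Eynard, E. Garcia-Failde, *From topological recursion to wave functions and PDEs quantizing hyperelliptic curves*, arXiv:1911.07795.

[EGMO] B. Eynard, E. Garcia-Failde, O. Marchal, N. Orantin, *Quantization of classical spectral curves via topological recursion*, arXiv:2106.04339.

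[EM] B. Eynard, M. Mariño, *A holomorphic and background independent partition function for matrix models and topological strings*, J. Geom. Phys. 61 (2011).

[EO] B. Eynard, N. Orantin, *Invariants of algebraic curves and topological expansion*, Commun. Number Theory Phys. 1 (2007).

[Fay] J. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352, 1973.

[GMN] D. Gaiotto, G. Moore, A. Neitzke, *Wall-crossing, Hitchin systems, and the WKB approximation*, Adv. Math. 234 (2013).

[IK] K. Iwaki, O. Kidwai, *Topological recursion and uncoupled BPS structures II*, Commun. Math. Phys. 399 (2023).

[ILP] A. Its, O. Lisovyy, A. Prokhorov, *Monodromy dependence and connection formulae for isomonodromic tau functions*, Duke Math. J. 167 (2018).

[IM] K. Iwaki, M. Mariño, *Resurgent structure of the topological string and the first Painlevé equation*, SIGMA 20 (2024).

[IMS] K. Iwaki, O. Marchal, A. Saenz, *Painlevé equations, topological type property and reconstruction by the topological recursion*, arXiv:1601.02517.

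[IT] K. Iwaki, N. Tamarin, *Resurgence and modularity in the first Painlevé equation*, arXiv:2610.38584.

[Iw] K. Iwaki, *2-parameter τ-function for the first Painlevé equation*, Commun. Math. Phys. 377 (2020).

[Kl] R. Klimov, *On generalized WKB expansion of monodromy generating function*, arXiv:2206.10578.

[MO] O. Marchal, N. Orantin, *Quantization of hyper-elliptic curves from isomonodromic systems and topological recursion*, J. Geom. Phys. 171 (2022).

[P] *Borel summation, exact WKB and the direct monodromy problem for the six Painlevé equations*, arXiv:2612.07304.
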